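# Localising subcategories over absolutely flat rings: a classification and a proper class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in ZFC, a Boolean ring of cardinality $\aleph_\omega$ whose derived category has a proper class of localising subcategories, each generated by one faithfully flat module. It also has a proper class of cohomological Bousfield classes. For subcategories generated by modules, the bound $\aleph_\omega$ is optimal among absolutely flat rings: with fewer than $\aleph_\omega$ idempotents, these subcategories are classified by the sublocales of the spectrum. For a class of absolutely flat rings containing all semi-artinian ones and all countable ones, sublocales classify every localising subcategory. This last classification can fail with $\aleph_1$ idempotents.

## 1. Introduction

All rings are commutative and unital. We write $\mathsf D(R)$ for the unbounded derived category and $\operatorname{Loc}(\mathcal X)$ for the localising subcategory generated by $\mathcal X$. The *cohomological Bousfield class* of $X$ is
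$${}^\perp X=\{Y:\operatorname{RHom}_R(Y,X)=0\}.$$
A ring is *absolutely flat* if all its modules are flat.

### Previous results

For noetherian $R$, Neeman [N92] classified the localising subcategories of $\mathsf D(R)$ by the subsets of $\operatorname{Spec}R$. Stevenson [S14] proved the same classification, together with the telescope conjecture, for the absolutely flat approximation $S^{\mathrm{abs}}$ of a ring $S$ with noetherian spectrum.

Both results have since been extended.

- The telescope conjecture holds for every absolutely flat ring (Bazzoni and Šťovíček [BŠ]).
- For an absolutely flat ring, the classification by subsets holds if and only if the ring is semi-artinian (Stevenson [S14], [S17, Theorem 6.3]).
- The classification by subsets holds for every ring with Gabriel dimension (Balchin, Gómez and Stevenson [BGS]).

These results do not describe the localising subcategories over an absolutely flat ring that is not semi-artinian.

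The introduction of [S14] also raises a more basic problem: do the localising subcategories of the derived category of a commutative ring always form a set? This is recorded as open in [BGS] (May 2026). The corresponding problem for cohomological Bousfield classes is recorded as open, for tensor triangulated categories in general, in [LB] (August 2026). Homological Bousfield classes do form a set, by Ohkawa's theorem as generalised in [IK].

### New results

Our main theorem answers both problems negatively.

**Theorem A.** *Let $k$ be a field. There are an absolutely flat $k$-algebra $R_\omega$, generated by $\aleph_\omega$ idempotents, and a class $\mathcal M$ of faithfully flat $R_\omega$-modules, containing $R_\omega$, with the following property. For every set $\mathcal N\subseteq\mathcal M$ there is $M\in\mathcal M$ such that*
$$\operatorname{Ext}^i_{R_\omega}(M,N)=0\qquad\text{for all }N\in\mathcal N\text{ and all }i\ge0 .$$
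*If $S$ is any ring surjecting onto $R_\omega$, then the subcategories $\operatorname{Loc}(M)\subseteq\mathsf D(S)$ with $M\in\mathcal M$ form a proper class. So do the cohomological Bousfield classes ${}^\perp M$.*

Here "proper class" means that there are arbitrarily large sets of modules giving pairwise distinct subcategories. For $k=\mathbb F_2$, the ring $R_\omega$ is Boolean of cardinality $\aleph_\omega$. For $S$ one can also take a polynomial ring in at least $\aleph_\omega$ variables over $\mathbb Z$ or over any field.

Next we extend Stevenson's classification. Call an absolutely flat ring *piecewise hereditary* if every nonzero quotient ring has a nonzero direct factor that is hereditary. Define *piecewise of finite global dimension* in the same way.

A *hereditary torsion class* is a class of modules closed under submodules, quotients, extensions and direct sums. For such a class $\mathcal T$, let $\mathsf D_{\mathcal T}(R)$ be the localising subcategory of complexes with all cohomology in $\mathcal T$. Over an absolutely flat ring, hereditary torsion classes correspond to the nuclei on the frame of open subsets of $\operatorname{Spec}R$, that is, to the sublocales of $\operatorname{Spec}R$ (Lemma 5.3).

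**Theorem B.** *Let $R$ be absolutely flat.*

1. *Suppose $R$ is piecewise of finite global dimension, as is the case if $R$ has fewer than $\aleph_\omega$ idempotents. For every localising subcategory $\mathcal L$, the class $\mathcal T=\mathcal L\cap\operatorname{Mod}R$ is a hereditary torsion class, and*
$$\operatorname{Loc}(\mathcal T)\subseteq\mathcal L\subseteq\mathsf D_{\mathcal T}(R).$$
*The map $\mathcal T\mapsto\operatorname{Loc}(\mathcal T)$ is an order isomorphism from hereditary torsion classes to localising subcategories generated by modules.*
2. *Suppose $R$ is piecewise hereditary, as is the case if $R$ is semi-artinian or has countably many idempotents. Then $\operatorname{Loc}(\mathcal T)=\mathsf D_{\mathcal T}(R)$ for all $\mathcal T$. Thus the sublocales of $\operatorname{Spec}R$ classify all localising subcategories of $\mathsf D(R)$. Each of these subcategories is ${}^\perp E$ for an injective module $E$.*

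Over a semi-artinian ring, hereditary torsion classes correspond to sets of simple modules. So part (2) contains the classifications of [S14] and [S17]. It also covers $S^{\mathrm{abs}}$ for every countable ring $S$, with no condition on $\operatorname{Spec}S$. Part (1) shows that the number of idempotents in Theorem A cannot be lowered.

The restriction to subcategories generated by modules in part (1) is necessary.

**Theorem C.** *Let $k$ be a field. There are a $k$-algebra $R_1$ generated by $\aleph_1$ idempotents, a semisimple $R_1$-module $M\neq0$, and a complex $Y$ such that*
$$H^n(Y)\cong M\ \text{ for all }n\in\mathbb Z,\qquad \operatorname{RHom}_{R_1}(M,Y)=0 .$$
*Consequently $\mathsf D(R_1)$ has a localising subcategory that is not generated by modules.*

For example, let $C_\kappa=k[x_i:i<\kappa]/(x_i^2-x_i)$, the ring of locally constant functions $\{0,1\}^\kappa\to k$. The three theorems give the following.

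| $\kappa$ | Localising subcategories of $\mathsf D(C_\kappa)$ |
|---|---|
| $\kappa\le\aleph_0$ | All are classified by the sublocales of $\{0,1\}^\kappa$. |
| $\aleph_1\le\kappa<\aleph_\omega$ | Those generated by modules are classified by sublocales, and there are others. |
| $\kappa\ge\aleph_\omega$ | Those generated by a single module already form a proper class. |

We do not decide whether the additional subcategories in the middle row form a set. We make no claim about the stable homotopy category.

### Sources of the methods

Infinite tensor products were used to produce many localising subcategories by Neeman [N00] and by Dwyer and Palmieri [DP]. Using the cardinals $\aleph_0<\aleph_1<\cdots$ to push cohomology into high degrees is familiar from the cohomology of locally finite groups. It also appears in the non-descendable faithfully flat maps of Aoki [A] and Zelich [Z].

Lemma 3.2 is a diagonal argument at a strong limit cardinal, of the kind used by Shelah and by Dugas and Göbel to construct large rigid abelian groups. Lemma 5.1 adapts Mathew's argument for descendability [M, §3].

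## 2. Preliminaries

We use the following standard facts.

**(P1)** A localising subcategory of $\mathsf D(R)$ is closed under direct summands and under derived tensor product with any complex. The modules in it are closed under filtered colimits, and hence under transfinite extensions.

**(P2)** If $R$ is absolutely flat, its localisations at primes are fields. Hence tensor products need not be derived, and $H^*(X\otimes_RY)\cong H^*X\otimes_RH^*Y$ naturally. Every quotient ring $S$ is absolutely flat, and restriction $\mathsf D(S)\to\mathsf D(R)$ is fully faithful because $S\otimes^{\mathbf L}_RS=S$. In particular $\operatorname{gl.dim}S\le\operatorname{gl.dim}R$.

**(P3)** Let $R$ be absolutely flat, and let $X,N$ be modules with $\operatorname{Ext}^i_R(X,N)=0$ for $i<r$. Then for every module $Z$,
$$\operatorname{Ext}^i_R(Z\otimes_RX,N)=0\quad(i<r),\qquad \operatorname{Ext}^r_R(Z\otimes_RX,N)\cong\operatorname{Hom}_R\big(Z,\operatorname{Ext}^r_R(X,N)\big).$$
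This follows from $\operatorname{RHom}(Z\otimes X,N)\cong\operatorname{RHom}(Z,\operatorname{RHom}(X,N))$.

**(P4)** A $k$-algebra generated by idempotents is a directed union of finite products of copies of $k$, so it is absolutely flat. If it is generated by $\kappa\ge\aleph_0$ idempotents, then it has at most $\kappa$ idempotents and is a quotient of $C_\kappa$.

**(P5)** An absolutely flat ring with at most $\aleph_n$ idempotents has global dimension at most $n+1$. Indeed, $R/I$ is the directed colimit of the projective modules $R/Re$, where $e$ runs through the idempotents of $I$. By Osofsky [O], a directed colimit of at most $\aleph_n$ projective modules has projective dimension at most $n+1$.

We also need infinite tensor products. Given $k$-vector spaces $V_j$ with nonzero base points $v_j$, let $\bigotimes_jV_j$ be the direct limit of the finite tensor products, where the transition maps insert base points. It has the base point $\otimes_jv_j$. For each $j$ it decomposes as $V_j\otimes\bigotimes_{l\ne j}V_l$. Any given element lies in $v_j\otimes\bigotimes_{l\ne j}V_l$ for all but finitely many $j$.

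Algebras have base point $1$. If $V_j$ is a module over a $k$-algebra $B_j$, then $\bigotimes V_j$ is a module over $\bigotimes B_j$. In Sections 3 and 4, unadorned tensor products are over $k$.

## 3. The construction at one regular cardinal

Fix a field $k$ and an infinite regular cardinal $\theta$. We construct an algebra $A$, an $A$-module $Q$ of dimension at most $\theta$, and a class $\mathcal M(\theta)$ of $A$-modules. Proposition 3.1 gives many modules that receive no nonzero map from $Q$. Proposition 3.3 shows that, for any fixed target, $Q$ can be replaced by a member of $\mathcal M(\theta)$.

In the algebra $k^\theta$ of all functions $\theta\to k$, let $e_\xi$ be the characteristic function of $\{\zeta:\zeta<\xi\}$, for $\xi<\theta$. Let $g$ be the characteristic function of the even ordinals, and put $g_\xi=ge_\xi$. Let $B\subseteq k^\theta$ be the subalgebra generated by all $e_\xi$ and $g_\xi$. Every element of $B$ is eventually constant, while $g$ is not.

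A $B$-module $P$ with base point $p$ is **admissible** if:

- (a) the map $B\to P$, $b\mapsto bp$, is injective;
- (b) whenever $u\in P$ and $c\in k$ satisfy $e_\xi u=c\,g_\xi p$ for all $\xi<\theta$, we have $u=0$ and $c=0$.

The pair $(B,1)$ is admissible, since the equations in (b) say that $u=cg$.

Put $A=\bigotimes_{j<\theta}B$, and write $b^{(j)}$ for the copy of $b\in B$ in the $j$th factor. Let $\mathcal M(\theta)$ be the class of pointed $A$-modules
$$P^{\otimes\theta}=\bigotimes_{j<\theta}P,\qquad (P,p)\text{ admissible}.$$
It contains $A$. By (a), the base point of each member has zero annihilator in $A$.

For $i<\theta$, let $Q(i)$ be the $A$-module with generators $w$ and $u_j$ $(i\le j<\theta)$ and relations
$$e_\xi^{(j)}u_j=g_\xi^{(j)}w\qquad(i\le j<\theta,\ \xi<\theta).\tag{3.1}$$
Put $Q=\bigoplus_{i<\theta}Q(i)$. Both $A$ and $Q$ have dimension at most $\theta$ over $k$.

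Call a $k$-linear functor $\Phi$ from vector spaces to vector spaces **$\theta$-small** if, for every $V$, each element of $\Phi(V)$ comes from $\Phi(U)$ for some subspace $U\subseteq V$ of dimension $<\theta$. Any $k$-linear functor preserves finite direct sums. It also preserves injections, since injections of vector spaces split. If $M$ is an $A$-module, then $\Phi(M)$ is an $A$-module by functoriality.

**Proposition 3.1.** *If $M\in\mathcal M(\theta)$ and $\Phi$ is $\theta$-small, then $\operatorname{Hom}_A(Q,\Phi(M))=0$.*

*Proof.* Write $M=P^{\otimes\theta}$. For $j<\theta$, separate the $j$th factor to write $M=P\otimes M'_j$.

*Claim.* Let $U\subseteq p\otimes M'_j$ be a subspace of dimension $<\theta$. Suppose that $w\in\Phi(M)$ comes from $\Phi(U)$, and that $u\in\Phi(M)$ satisfies $e^{(j)}_\xi u=g_\xi^{(j)}w$ for all $\xi<\theta$. Then $u=w=0$.

To prove the claim, choose $U'\subseteq M$ of dimension $<\theta$ and preimages $u'\in\Phi(U')$ of $u$ and $w'\in\Phi(U)$ of $w$. Consider the linear maps
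$$\rho_\xi:U'\oplus U\to M,\qquad(x,y)\mapsto e^{(j)}_\xi x-g^{(j)}_\xi y .$$
For $\zeta\le\xi$ we have $\rho_\zeta=e_\zeta^{(j)}\rho_\xi$, so the kernels decrease as $\xi$ grows.

The intersection of the kernels is zero. Indeed, in terms of a basis $(m_l)$ of $M'_j$, write $x=\sum x_l\otimes m_l$ and $y=\sum c_lp\otimes m_l$. If every $\rho_\xi$ kills $(x,y)$, then $e_\xi x_l=c_lg_\xi p$ for all $\xi$ and $l$. By (b), all $x_l$ and $c_l$ vanish.

It follows that on any finite-dimensional subspace, $\rho_\xi$ is injective for all large $\xi$. The space $U'\oplus U$ is a union of fewer than $\theta$ finite-dimensional subspaces, and $\theta$ is regular. Hence some $\rho_\xi$ is injective. Then $\Phi(\rho_\xi)$ is injective, and it sends $(u',w')$ to $e^{(j)}_\xi u-g^{(j)}_\xi w=0$. This proves the claim.

A homomorphism $Q(i)\to\Phi(M)$ is given by elements $w,u_j\in\Phi(M)$ satisfying (3.1). Choose $U\subseteq M$ of dimension $<\theta$ such that $w$ comes from $\Phi(U)$. A basis of $U$ involves fewer than $\theta$ tensor factors in total, so $U\subseteq p\otimes M'_j$ for some $j\ge i$. The claim gives $w=0$. Applying the claim with $U=0$ then gives $u_j=0$ for every $j\geq i$. ∎

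**Lemma 3.2.** *For every $k$-vector space $W$ there is an admissible pair $(P,p)$ with the following property. For every $k$-linear map $\varphi:P\to W$ there is $y\in P$ such that*
$$\varphi(e_\xi y)=\varphi(g_\xi p)\qquad\text{for all }\xi<\theta .$$

*Proof.* Choose a strong limit cardinal $\lambda$ of cofinality $\theta$ that is larger than $|W|$, $|k|$ and $\theta$. For example, take $\beth_{\alpha+\theta}$ with $\alpha$ large. Then
$$\lambda^{<\theta}=\lambda,\qquad \lambda^\theta=2^\lambda,\qquad |W|^\theta<\lambda .$$
The first equality holds because sequences in $\lambda$ of length $<\theta$ are bounded and $\lambda$ is a strong limit. The second follows from $2^\lambda=(2^{<\lambda})^{\operatorname{cf}\lambda}$.

Let $K$ be a vector space of dimension $\lambda$. The space $K^\theta$ of all functions $\theta\to K$ is a $k^\theta$-module of cardinality $2^\lambda$. Its submodule $K_{\mathrm b}$ of functions with bounded support has cardinality $\lambda$. Let $p\in K^\theta$ be a nonzero constant function. Then $p$ and $gp$ are linearly independent modulo $K_{\mathrm b}$.

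List all linear maps $K_{\mathrm b}\to W$ as $(\varphi_\nu)_{\nu<2^\lambda}$, allowing repetitions. Let $H_\nu$ be the kernel of the linear map
$$K^\theta\to W^\theta,\qquad d\mapsto\big(\varphi_\nu(e_\xi d)\big)_{\xi<\theta}.$$
Since $|W^\theta|<\lambda$, we have $|H_\nu|=2^\lambda$. Recursively choose $d_\nu\in H_\nu$ outside the linear span of
$$K_{\mathrm b}\cup\{p,gp\}\cup\{d_{\nu'}:\nu'<\nu\}.$$
This is possible because that span has cardinality at most $\max(\lambda,|\nu|)<2^\lambda$. The elements $p$, $gp$ and all the $d_\nu$ are then linearly independent modulo $K_{\mathrm b}$.

Set
$$P=K_{\mathrm b}+kp+\sum_{\nu<2^\lambda}k\,(gp+d_\nu).$$
Every element of $B$ is a constant plus a function of bounded support, so $P$ is a $B$-submodule of $K^\theta$. By the linear independence just noted, $gp\notin P$.

Condition (a) is clear. The equations in (b) say that $u=c\,gp$, which forces $c=0$ and $u=0$. So $(P,p)$ is admissible.

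Given $\varphi:P\to W$, choose $\nu$ with $\varphi|_{K_{\mathrm b}}=\varphi_\nu$, and put $y=gp+d_\nu$. Then
$$\varphi(e_\xi y)=\varphi(g_\xi p)+\varphi_\nu(e_\xi d_\nu)=\varphi(g_\xi p).\qquad∎$$

**Proposition 3.3.** *Let $W$ be an $A$-module with $\operatorname{Hom}_A(Q,W)=0$. Then $\operatorname{Hom}_A(M,W)=0$ for some $M\in\mathcal M(\theta)$.*

*Proof.* Apply Lemma 3.2 to the underlying vector space of $W$, and put $M=P^{\otimes\theta}$. Let $\psi:M\to W$ be $A$-linear, and let $m\in M$. There is $i<\theta$ such that, for every $j\ge i$, we can write $m=p\otimes m_j$ in the decomposition $M=P\otimes M'_j$.

For such $j$, apply the lemma to the linear map $x\mapsto\psi(x\otimes m_j)$ to obtain $y_j\in P$. Put $u_j=\psi(y_j\otimes m_j)$. For all $\xi<\theta$,
$$e^{(j)}_\xi u_j=\psi(e_\xi y_j\otimes m_j)=\psi(g_\xi p\otimes m_j)=g_\xi^{(j)}\psi(m).$$
These are the relations (3.1), so there is a homomorphism $Q(i)\to W$ sending $w$ to $\psi(m)$. By hypothesis it is zero. Thus $\psi(m)=0$. ∎

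## 4. Proof of Theorem A

For $n<\omega$, let $A_n$ and $Q_n$ be the algebra and module of Section 3 for $\theta=\aleph_n$. Define
$$R=R_\omega=\bigotimes_{n<\omega}A_n,\qquad \mathcal M=\Big\{\bigotimes_{n<\omega}M_n\ :\ M_n\in\mathcal M(\aleph_n)\Big\}.$$
The algebra $R$ is generated by $\aleph_\omega$ idempotents, so it is absolutely flat. It belongs to $\mathcal M$. Each $M\in\mathcal M$ contains a copy of $R$, generated by its base point. Hence $M$ is flat with nonzero localisation at every prime. These localisations are its fibres, so $M$ is faithfully flat.

For an $A_n$-module $Z$, write $\overline Z=R\otimes_{A_n}Z$. For a sequence $X=(X_n)_{n<\omega}$ of $R$-modules and a finite set $F\subseteq\omega$, let $X_F$ be the tensor product over $R$ of the $X_n$ with $n\in F$. In particular $X_\emptyset=R$.

Given an $R$-module $N$, call $X$ **$N$-regular** if
$$\operatorname{Ext}^i_R(X_F,N)=0\qquad\text{for all finite }F\subseteq\omega\text{ and all }i<|F| .$$

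**Lemma 4.1.** *The sequence $X=(\overline{Q_n})_{n<\omega}$ is $N$-regular for every $N\in\mathcal M$.*

*Proof.* Write $N=\bigotimes_m N_m$ with $N_m\in\mathcal M(\aleph_m)$. We use induction on $|F|$. There is nothing to prove for $F=\emptyset$.

Let $n=\max F$, $G=F\setminus\{n\}$ and $r=|G|$. By induction, $\operatorname{Ext}_R^i(X_G,N)=0$ for $i<r$. By (P3), it remains to prove
$$\operatorname{Hom}_{A_n}\big(Q_n,\operatorname{Ext}^r_R(X_G,N)\big)=0.\tag{4.1}$$

Put
$$A'=\bigotimes_{m\in G}A_m,\qquad Q'=\bigotimes_{m\in G}Q_m,\qquad N'=\bigotimes_{m\ne n}N_m .$$
Then $X_G=R\otimes_{A'}Q'$, and $R$ is free over $A'$. Also $N=N'\otimes N_n$, with $A'$ acting on the first factor and $A_n$ on the second. Hence, as $A_n$-modules,
$$\operatorname{Ext}^r_R(X_G,N)\cong\Phi(N_n),\qquad\text{where }\ \Phi(V)=\operatorname{Ext}^r_{A'}(Q',N'\otimes V).$$

We check that $\Phi$ is $\aleph_n$-small. If $G=\emptyset$, then $A'=Q'=k$. Otherwise $n\geq1$, and $A'$ and $Q'$ have dimension at most $\aleph_{n-1}$. In both cases $Q'$ has a resolution $L_\bullet$ by free $A'$-modules of rank $<\aleph_n$. A cocycle $L_r\to N'\otimes V$ therefore takes values in $N'\otimes U$ for some subspace $U\subseteq V$ of dimension $<\aleph_n$. It is still a cocycle as a map to $N'\otimes U$. So its class comes from $\Phi(U)$.

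Now (4.1) follows from Proposition 3.1. ∎

**Lemma 4.2.** *Let $N$ be any $R$-module such that $(\overline{Q_n})_{n<\omega}$ is $N$-regular. Then $\operatorname{RHom}_R(M,N)=0$ for some $M\in\mathcal M$.*

*Proof.* We replace the $Q_n$ one at a time. Suppose we have chosen $M_m\in\mathcal M(\aleph_m)$ for $m<n$ so that
$$X=(\overline{M_0},\dots,\overline{M_{n-1}},\overline{Q_n},\overline{Q_{n+1}},\dots)$$
is $N$-regular. For finite $F\subseteq\omega\setminus\{n\}$, put $W_F=\operatorname{Ext}_R^{|F|}(X_F,N)$. By (P3), every $A_n$-module $Z$ satisfies
$$\operatorname{Ext}^i_R(\overline Z\otimes_RX_F,N)\cong\begin{cases}0&i<|F|,\\ \operatorname{Hom}_{A_n}(Z,W_F)&i=|F|.\end{cases}\tag{4.2}$$

Taking $Z=Q_n$ and using regularity for $F\cup\{n\}$ gives $\operatorname{Hom}_{A_n}(Q_n,W_F)=0$. Apply Proposition 3.3 to $\prod_FW_F$. It gives $M_n\in\mathcal M(\aleph_n)$ with $\operatorname{Hom}_{A_n}(M_n,W_F)=0$ for all these $F$. By (4.2) with $Z=M_n$, the sequence stays $N$-regular when $\overline{Q_n}$ is replaced by $\overline{M_n}$.

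Continue for all $n$. Each regularity condition involves only finitely many terms, so the final sequence $(\overline{M_n})_{n<\omega}$ is $N$-regular.

Put $M=\bigotimes_nM_n\in\mathcal M$. For every $r\ge1$ we have
$$M\cong Z_r\otimes_R\overline{M_0}\otimes_R\cdots\otimes_R\overline{M_{r-1}},\qquad Z_r=A_0\otimes\cdots\otimes A_{r-1}\otimes\bigotimes_{n\ge r}M_n .$$
Regularity and (P3) give $\operatorname{Ext}^i_R(M,N)=0$ for $i<r$. Since $r$ is arbitrary, all these groups vanish. ∎

*Proof of Theorem A.* Let $\mathcal N\subseteq\mathcal M$ be a set. Ext commutes with products in the second variable. So Lemma 4.1 shows that $(\overline{Q_n})$ is regular for the module $\prod_{N\in\mathcal N}N$. Lemma 4.2 gives $M\in\mathcal M$ with $\operatorname{RHom}_R(M,N)=0$ for all $N\in\mathcal N$. This is the first assertion.

Let $S\to R$ be a surjective ring homomorphism. We claim that $\operatorname{RHom}_R(M,N)=0$ implies $\operatorname{RHom}_S(M,N)=0$ for all $R$-modules $M,N$. Consider the first-quadrant change-of-rings spectral sequence
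$$E_2^{s,t}=\operatorname{Ext}^s_R\big(\operatorname{Tor}^S_t(R,M),N\big)\Longrightarrow\operatorname{Ext}_S^{s+t}(M,N).$$
As $M$ is flat over $R$, we have $\operatorname{Tor}_t^S(R,M)\cong\operatorname{Tor}^S_t(R,R)\otimes_RM$. This is an isomorphism of $S$-modules, and hence of $R$-modules. By (P3) the $E_2$-page vanishes, which proves the claim.

For any ordinal $\gamma$, transfinite recursion now gives modules $M^\alpha\in\mathcal M$, for $\alpha<\gamma$, with
$$\operatorname{RHom}_S(M^\beta,M^\alpha)=0\qquad(\alpha<\beta<\gamma).$$
Let $\alpha<\beta$. In $\mathsf D(S)$ we have $\operatorname{Loc}(M^\beta)\subseteq{}^\perp M^\alpha$. But $M^\alpha\notin{}^\perp M^\alpha$, because $M^\alpha\neq0$. Hence $\operatorname{Loc}(M^\alpha)\ne\operatorname{Loc}(M^\beta)$. Likewise $M^\beta$ lies in ${}^\perp M^\alpha$ and not in ${}^\perp M^\beta$, so ${}^\perp M^\alpha\ne{}^\perp M^\beta$. Since $\gamma$ is arbitrary, the theorem follows. ∎

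## 5. Proof of Theorem B

The examples named in the theorem satisfy its hypotheses. For the bounds on idempotents this is (P5). If $R$ is semi-artinian, every nonzero quotient ring has a simple ideal. That ideal is generated by an idempotent, so it is a direct factor which is a field.

**Lemma 5.1.** *Let $S$ be absolutely flat of global dimension $d<\infty$, and let $X\in\mathsf D(S)$. If some element of $H^0X$ has zero annihilator, then $S\in\operatorname{Loc}(X)$.*

*Proof.* Call a morphism a *ghost* if it is zero on cohomology. We recall the standard ghost lemma: if every $H^iY$ has projective dimension at most $d$, then any composite of $d+1$ ghosts starting at $Y$ is zero.

For $d=0$, the complex $Y$ is a sum of shifts of projective modules, and the assertion is clear. For $d>0$, choose a map from such a sum to $Y$ that is surjective on cohomology, and let $Y'$ be its cone. The cohomology modules of $Y'$ have projective dimension at most $d-1$. The first ghost factors through $Y'$, so the whole composite factors through a composite of $d$ ghosts starting at $Y'$. That composite vanishes by induction.

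Now represent the given element by a map $S\to X$, and form a triangle $F\xrightarrow{f}S\to X\to F[1]$. Since $S\to H^0X$ is injective, $f$ is a ghost. By (P2), each map $f\otimes\mathrm{id}$ in
$$F^{\otimes(d+1)}\to F^{\otimes d}\to\cdots\to F\to S$$
is a ghost, where tensor products are over $S$. The cones of these maps are the objects $X\otimes_SF^{\otimes i}$, which lie in $\operatorname{Loc}(X)$. By the octahedral axiom, the cone of the composite lies in $\operatorname{Loc}(X)$. The composite is zero, so $S$ is a summand of its cone. ∎

Suppose that $R$ is piecewise of finite global dimension. Build a continuous increasing chain of ideals from $I_0=0$ to $R$ as follows. If $I_\alpha\ne R$, let $S_\alpha=I_{\alpha+1}/I_\alpha$ be a nonzero direct factor of $R/I_\alpha$ of finite global dimension. If $R$ is piecewise hereditary, choose $S_\alpha$ hereditary.

Each $S_\alpha$ is also a quotient ring of $R$. By (P1), $R\in\operatorname{Loc}(S_\alpha:\alpha)$. Tensoring gives
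$$X\in\operatorname{Loc}(X\otimes_RS_\alpha:\alpha)\qquad\text{for every }X\in\mathsf D(R).\tag{5.1}$$

**Proposition 5.2.** *If $R$ is piecewise of finite global dimension and $X\in\mathsf D(R)$, then every subquotient of every $H^iX$ lies in $\operatorname{Loc}(X)$.*

*Proof.* We may assume $i=0$. First consider a cyclic submodule $R/I\hookrightarrow H^0X$. Fix $\alpha$ and put $S=(R/I)\otimes_RS_\alpha$. This is a quotient of $S_\alpha$, so it has finite global dimension.

Tensoring the inclusion with $S$ gives an injection $S\hookrightarrow H^0(X\otimes_RS)$. Lemma 5.1 and restriction of scalars show that, in $\mathsf D(R)$,
$$S\in\operatorname{Loc}(X\otimes_RS)\subseteq\operatorname{Loc}(X).$$
This holds for every $\alpha$. Applying (5.1) to $R/I$ gives $R/I\in\operatorname{Loc}(X)$.

Any cyclic subquotient of $H^0X$ is a quotient $R/J$ of a cyclic submodule $R/I$. Then $R/J\cong R/I\otimes_RR/J$ lies in $\operatorname{Loc}(X)$. Finally, any subquotient is a transfinite extension of cyclic subquotients, so (P1) applies. ∎

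*Proof of Theorem B.* (1) Let $\mathcal L$ be localising and put $\mathcal T=\mathcal L\cap\operatorname{Mod}R$. This class is closed under extensions and direct sums. By Proposition 5.2, it is closed under subquotients and $\mathcal L\subseteq\mathsf D_{\mathcal T}(R)$. Clearly $\operatorname{Loc}(\mathcal T)\subseteq\mathcal L$, with equality if $\mathcal L$ is generated by modules.

Conversely, every hereditary torsion class $\mathcal T$ satisfies
$$\mathcal T\subseteq\operatorname{Loc}(\mathcal T)\cap\operatorname{Mod}R\subseteq\mathsf D_{\mathcal T}(R)\cap\operatorname{Mod}R=\mathcal T .$$
This gives the order isomorphism.

(2) Let $X\in\mathsf D_{\mathcal T}(R)$. Over a hereditary ring, every complex is isomorphic in the derived category to the sum of its shifted cohomology modules. Hence
$$X\otimes_RS_\alpha\cong\bigoplus_i\,(H^iX\otimes_RS_\alpha)[-i]\in\operatorname{Loc}(\mathcal T).$$
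By (5.1), $X\in\operatorname{Loc}(\mathcal T)$. Thus $\operatorname{Loc}(\mathcal T)=\mathsf D_{\mathcal T}(R)$, and by (1) every localising subcategory has this form.

Every hereditary torsion class is $\{M:\operatorname{Hom}_R(M,E)=0\}$ for some injective module $E$ [St, Chapter VI]. Since $H^{-i}\operatorname{RHom}_R(X,E)=\operatorname{Hom}_R(H^iX,E)$, we obtain $\mathsf D_{\mathcal T}(R)={}^\perp E$. ∎

It remains to translate torsion classes into topology. The link between torsion theories and nuclei is classical, and we include the case we need.

All ideals of an absolutely flat ring are radical, so they form a frame isomorphic to the frame of open subsets of $\operatorname{Spec}R$. A *nucleus* is a self-map $j$ of this frame satisfying
$$I\subseteq j(I)=j(j(I)),\qquad j(I\cap J)=j(I)\cap j(J).$$
Sublocales correspond by definition to nuclei, with the order reversed.

**Lemma 5.3.** *Let $R$ be absolutely flat. For a hereditary torsion class $\mathcal T$, let $j_{\mathcal T}(I)/I$ be the largest submodule of $R/I$ lying in $\mathcal T$. Then $\mathcal T\mapsto j_{\mathcal T}$ is an order isomorphism from hereditary torsion classes to nuclei.*

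*Proof.* The map $j_{\mathcal T}$ is idempotent because $\mathcal T$ is closed under extensions. It preserves intersections because $R/(I\cap J)$ embeds in $R/I\oplus R/J$. Moreover $R/I\in\mathcal T$ if and only if $j_{\mathcal T}(I)=R$, and $\mathcal T$ is determined by its cyclic modules. So $\mathcal T\mapsto j_{\mathcal T}$ is an order embedding.

Given a nucleus $j$, let $\mathcal F$ be the filter of ideals $I$ with $j(I)=R$. We claim that
$$r\in j(I)\iff(I:r)\in\mathcal F.\tag{5.2}$$
Principal ideals are generated by idempotents, so we may assume $r=e$ is idempotent. If $e\in j(I)$, then $j((I:e))$ contains both $e$ and $1-e$. Conversely, if $j((I:e))=R$, then
$$e\in j(Re)\cap j((I:e))=j(Re\cap(I:e))\subseteq j(I).$$

Suppose that $J\in\mathcal F$ and $(I:r)\in\mathcal F$ for all $r\in J$. By (5.2), $J\subseteq j(I)$, so $R=j(J)\subseteq j(I)$. Thus $\mathcal F$ is a Gabriel filter. The modules all of whose elements have annihilator in $\mathcal F$ therefore form a hereditary torsion class $\mathcal T$ [St, Chapter VI]. By (5.2), $j=j_{\mathcal T}$. ∎

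## 6. Proof of Theorem C

We use a classical fact from the construction of Aronszajn trees [K, Chapter II, §5]. There are injections $a_\alpha:\alpha\to\omega$, for $\alpha<\omega_1$, such that $a_\beta|_\alpha$ and $a_\alpha$ differ at only finitely many places whenever $\alpha<\beta$.

**The ring.** Let $\Sigma$ be the set of finite sequences of countable ordinals. Write $t{*}\beta$ for the sequence $t$ followed by $\beta$. For $t\in\Sigma$ and $\alpha<\omega_1$, put
$$U(t,\alpha)=\{t\}\cup\{s\in\Sigma: s\text{ has }t{*}\beta\text{ as an initial segment for some }\beta\ge\alpha\}.$$
Let $R=R_1\subseteq k^\Sigma$ be the subalgebra generated by the characteristic functions of these $\aleph_1$ sets. By (P4) and (P5), it is absolutely flat of global dimension at most $2$.

Let $\mathfrak m_t$ be the kernel of evaluation at $t$, and put $k(t)=R/\mathfrak m_t$. Let $f_{t,\alpha}$ be the characteristic function of $\Sigma\setminus U(t,\alpha)$. For fixed $t$, each generator of $R$ is constant on $U(t,\alpha)$ for all large $\alpha$. The same is then true of every element of $R$. Hence $\mathfrak m_t$ is the increasing union of the ideals $Rf_{t,\alpha}$. Note also that every countable subset of $\Sigma\setminus\{t\}$ is disjoint from some $U(t,\alpha)$.

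For a vector space $V$, let $V^{(\Sigma)}\subseteq V^\Sigma$ be the submodule of finitely supported functions, and put $C(V)=V^\Sigma/V^{(\Sigma)}$.

**Lemma 6.1.** *Let $V$ have dimension $\mu=|k|^{\aleph_1}$. Then for every $t\in\Sigma$,*
$$\operatorname{Hom}_R(k(t),C(V))=0,\qquad \dim_k\operatorname{Ext}^1_R(k(t),C(V))=\mu .$$

*Proof.* Suppose $h\in V^\Sigma$ has infinite support. Some $U(t,\alpha)$ misses a countably infinite part of that support, so $f_{t,\alpha}h$ has infinite support. Thus $\mathfrak m_t$ kills no nonzero element of $C(V)$. This is the first assertion.

For any vector space $V'$, put
$$\Psi(V')=\operatorname{Ext}^1_R(k(t),C(V'))=\operatorname{coker}\big(C(V')\to\operatorname{Hom}_R(\mathfrak m_t,C(V'))\big).$$
We have $|C(V)|\le\mu^{\aleph_1}=\mu$, and $\mathfrak m_t$ has $\aleph_1$ generators. Hence $|\Psi(V)|\le\mu$.

For the lower bound, let $V_0$ be a vector space with basis identified with $\omega$. Then $V\cong V_0^{(\mu)}$. The natural map $\Psi(V_0)^{(\mu)}\to\Psi(V)$ is injective, as one sees by applying the coordinate projections. So it suffices to show that $\Psi(V_0)\ne0$.

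Define $h_\alpha\in V_0^\Sigma$ by $h_\alpha(t{*}\beta)=a_\alpha(\beta)$ for $\beta<\alpha$, and let $h_\alpha$ vanish elsewhere. For $\alpha\le\alpha'$ we have $f_{t,\alpha}h_{\alpha'}=h_\alpha$ in $C(V_0)$. So $f_{t,\alpha}\mapsto h_\alpha$ defines a homomorphism $\mathfrak m_t\to C(V_0)$.

Suppose it extends to $R$, with $1$ mapping to the class of $h\in V_0^\Sigma$. Define $a:\omega_1\to V_0$ by $a(\beta)=h(t{*}\beta)$. For each $\alpha$, the function $a|_\alpha$ differs from $a_\alpha$ at only finitely many places. Countable subsets of $\omega_1$ are bounded, so $a(\beta)$ is a basis vector for all but finitely many $\beta$. Hence $a$ is constant on some countably infinite set. That set is contained in some $\alpha<\omega_1$, contradicting the injectivity of $a_\alpha$. ∎

**The complex.** Fix $V$ as in the lemma. Let $V_t$ denote $V$ with $R$ acting through evaluation at $t$. It is an injective $R$-module, because $R\to k(t)$ is flat. Put
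$$M=V^{(\Sigma)}=\bigoplus_tV_t,\qquad E^0=V^\Sigma=\prod_tV_t .$$
Let $E^1$ be an injective envelope of $C(V)$, and put $E^2=E^1/C(V)$. Since $\operatorname{gl.dim}R\le2$, we obtain an injective resolution
$$0\to M\to E^0\xrightarrow{\partial}E^1\xrightarrow{\partial'}E^2\to0 .$$

Identify $\operatorname{Hom}_R(k(t),E)$ with the submodule of $E$ killed by $\mathfrak m_t$. Then:

- $\operatorname{Hom}_R(k(t),E^0)=V_t$;
- $\operatorname{Hom}_R(k(t),E^1)=0$, by Lemma 6.1 and because $C(V)$ is essential in $E^1$;
- $\operatorname{Hom}_R(k(t),E^2)\cong\operatorname{Ext}^1_R(k(t),C(V))$, which has dimension $\mu$.

For each $t$, choose an isomorphism $V_t\to\operatorname{Hom}_R(k(t),E^2)$. Together these define a homomorphism $M\to E^2$. Extend it to $\varphi:E^0\to E^2$, using the injectivity of $E^2$. Define $Y$ by
$$Y^n=E^0\oplus E^1\oplus E^2\quad(n\in\mathbb Z),\qquad d(x,y,z)=(0,\ \partial x,\ \partial'y+\varphi x).$$
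We have $d^2=0$ because $\partial'\partial=0$.

**Its cohomology.** The first coordinate of a cycle lies in $\ker\partial=M$. Every element of $M$ occurs in this way, since $\partial'$ is surjective. Boundaries have first coordinate zero.

Conversely, let $(0,y,z)$ be a cycle. Then $\partial'y=0$, so $y=\partial x'$ for some $x'$. Choose $y'$ with $\partial'y'=z-\varphi x'$. Then $(0,y,z)=d(x',y',0)$. Hence $H^nY\cong M$ for all $n$.

**Orthogonality.** The subcomplexes with terms $E^2$ and $E^1\oplus E^2$ give a finite, degreewise split filtration of $Y$. Its factors have injective terms and zero differential. Each factor is a product of shifted injective modules, so it is K-injective. Hence $Y$ is K-injective.

Thus $\operatorname{RHom}_R(k(t),Y)$ is the complex with $V_t\oplus\operatorname{Hom}_R(k(t),E^2)$ in every degree and differential $(x,z)\mapsto(0,\varphi x)$. By the choice of $\varphi$, it is acyclic. Since $M$ is a direct sum of copies of the $k(t)$, we get $\operatorname{RHom}_R(M,Y)=0$.

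**Conclusion.** As $Y\ne0$, it follows that $Y\notin\operatorname{Loc}(M)$. By Theorem B(1), $\operatorname{Loc}(M)=\operatorname{Loc}(\mathcal T)$ for a hereditary torsion class $\mathcal T$ containing $M$. Then $Y$ lies in $\mathsf D_{\mathcal T}(R)$ but not in $\operatorname{Loc}(\mathcal T)$. The modules in $\mathsf D_{\mathcal T}(R)$ are exactly those in $\mathcal T$, so $\mathsf D_{\mathcal T}(R)$ is not generated by modules. ∎

For $\aleph_1\le\kappa<\aleph_\omega$, the ring $C_\kappa$ surjects onto $R_1$. By (P2), $\operatorname{RHom}_{C_\kappa}(M,Y)=0$, so the last paragraph applies to $C_\kappa$ as well. With Theorem B(1), this gives the middle row of the table in Section 1. The first row follows from Theorem B(2), and the last row from Theorem A and (P4).
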